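\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amssymb,amsfonts}
\usepackage{a4wide}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{df}{Definition}
\newtheorem{rmk}{Remark}

\newcommand{\dx}{\,{\rm d}x}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\dS}{\,{\rm d}S}
\newcommand{\Div}{{\rm div}\,}
\newcommand{\vr}{\varrho}
\newcommand{\vt}{\vartheta}
\newcommand{\vu}{\mathbf{u}}
\newcommand{\vf}{\mathbf{f}}
\newcommand{\vq}{\mathbf{q}}
\newcommand{\vn}{\mathbf{n}}
\newcommand{\vp}{\boldsymbol{\varphi}}
\newcommand{\vP}{\boldsymbol{\Psi}}
\newcommand{\tS}{\mathbb{S}}
\newcommand{\tT}{\mathbb{T}}
\newcommand{\tI}{\mathbb{I}}
\newcommand{\tD}{\mathbb{D}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Var}{\mathcal{V}}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title{Steady compressible Navier--Stokes--Fourier system without cold pressure: the isothermal and the ideal gas in three dimensions}
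\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct steady weak solutions with arbitrarily large data in bounded three-dimensional domains for pressure laws which are linear in the density. The first result concerns the isothermal Navier--Stokes equations with the no-slip condition. This is the endpoint $\gamma=1$ of the existence theory for $p=\vr^\gamma$, which so far required $\gamma>1$. The second result concerns the Navier--Stokes--Fourier system for the ideal gas $p=R\vr\vt$, $e=c_v\vt$, with no cold or radiative pressure, under the no-slip or the slip condition. The viscosities behave like $(1+\vt)^\alpha$, $0\leq\alpha\leq 1$, and the heat conductivity is assumed to grow like a power both for $\vt\to\infty$ and for $\vt\to0$. The solutions satisfy the entropy inequality and the local balance of total energy. The main step excludes concentrations of the kinetic energy without any superlinear growth of the pressure. It combines a test function built from a Monge--Amp\`ere equation with a logarithmic trace inequality.
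\end{abstract}

\section{Introduction}
\label{s1}

The steady motion of a viscous, heat conducting gas in a bounded domain $\Omega\subset\R^3$ is governed by the Navier--Stokes--Fourier (NSF) system
\begin{equation}\label{NSF}
\begin{aligned}
\Div(\vr\vu)&=0,\\
\Div(\vr\vu\otimes\vu)-\Div\tS+\nabla p&=\vr\vf,\\
\Div\big((\tfrac12\vr|\vu|^2+\vr e+p)\vu\big)+\Div\vq-\Div(\tS\vu)&=\vr\vf\cdot\vu .
\end{aligned}
\end{equation}
The unknowns are the density $\vr\geq0$, the velocity $\vu$ and the temperature $\vt>0$. The pressure $p$, the internal energy $e$, the viscous stress $\tS$ and the heat flux $\vq$ are determined by constitutive relations, and the force $\vf$ is given. On $\partial\Omega$, with outer normal $\vn$, we impose either the Dirichlet (no-slip) condition
\begin{equation}\label{Dir}
\vu=\mathbf 0
\end{equation}
or the Navier (complete slip) condition
\begin{equation}\label{Nav}
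\vu\cdot\vn=0,\qquad (\tS\vn)\times\vn=\mathbf 0 .
\end{equation}
Heat is exchanged with surroundings of temperature $\vt_0$,
\begin{equation}\label{Robin}
\vq\cdot\vn=L(\vt-\vt_0)\quad\text{on }\partial\Omega,
\end{equation}
and the total mass is prescribed,
\begin{equation}\label{mass}
\int_\Omega\vr\dx=M>0 .
\end{equation}
If $p$ and $\tS$ do not depend on $\vt$, the first two equations form a closed, barotropic system.

The two most common pressure laws of gas dynamics are the isothermal law $p\sim\vr$ and the ideal gas law $p=R\vr\vt$. Both have remained outside the three-dimensional theory for large data. For the barotropic system with $p=\vr^\gamma$, weak solutions were found by Lions \cite{Li} for $\gamma>\frac53$. Feireisl's compactness method \cite{Fe} brought $\gamma>\frac32$ within reach, see \cite{NN}. Potential estimates of the pressure, going back to Plotnikov and Soko{\l}owski \cite{PS} and to Frehse and his coauthors, led to $\gamma>\frac43$ in \cite{FSW2}. The range $\gamma>1$ was obtained in \cite{JZ} for periodic flows, in \cite{JN} for the slip condition and by Plotnikov and Weigant \cite{PW} for the no-slip condition. The case $\gamma=1$ was solved in two dimensions in \cite{FSW1}. In three dimensions the potential estimates do not prevent $\vr\vu\otimes\vu$ from concentrating on one-dimensional sets. Such concentrations were studied in \cite{PS}; to our knowledge they have not been excluded.

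For the full system, the first large data result with prescribed mass is \cite{MP}. Let $p\sim\vr^\gamma+\vr\vt$, and let the heat conductivity behave like $(1+\vt)^m$ and the viscosity like $(1+\vt)^\alpha$. For $\alpha=1$, variational entropy solutions exist if $\gamma>1$ and $m>\max\{\frac23,\frac{2}{3(\gamma-1)}\}$. The local balance of total energy needs in addition $\gamma>\frac43$ for \eqref{Dir} and $\gamma>\frac54$ for \eqref{Nav}; see \cite{NP1,NP2,JNP} and the survey \cite{MPZ}. Kreml, Piasecki, Pokorn\'y and Sk\v{r}\'\i\v{s}ovsk\'y \cite{KPPS} covered all $\alpha\in[0,1]$ under conditions which imply $\gamma>\frac32$, and Guo and Pokorn\'y \cite{GP} treated the hard sphere law. All these results rely on a pressure which is superlinear in the density, and the condition on $m$ above degenerates as $\gamma\to1$.

The purpose of this paper is to prove existence for the isothermal gas and for the ideal gas. The argument has three ingredients.

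First, we show that the pressure is integrable with a power greater than one as soon as the kinetic energy is bounded in a weighted $L^1$ space. We test the momentum equation by monotone vector fields, for which the convective term has a favourable sign. Testing a positive tensor by solutions of the Monge--Amp\`ere equation is Serre's idea \cite{Se}. In the presence of viscosity the Hessian of the potential must be capped. This was done by Hong, Peng and Zhu \cite{HPZ}, by means of barycentric optimal transport, for the evolutionary system with $\gamma>\frac43$. Our field is constructed differently, but it exploits the same alternative: either the Jacobian equation holds or an eigenvalue reaches the cap. Near the boundary we use the weights of \cite{PW}.

Second, and this is the central point, we turn the gain for the pressure into a gain for the kinetic energy (Proposition \ref{p_tail}). The Sobolev embedding would need $\vr\in L^{3/2}$ for this, but in our argument an arbitrarily small gain suffices. In the isothermal case it yields $\vr|\vu|^j\in L^1_{\rm loc}$ for every $j<4$.

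Third, the oscillations of the density are controlled only in $L^2$, which is the excluded endpoint in Feireisl's criterion for renormalization. We treat this endpoint by dominated convergence.

Section \ref{s2} contains the assumptions and the results, and Section \ref{s3} collects auxiliary facts. Sections \ref{s4} and \ref{s5} contain the estimates and the compactness argument common to both problems. The two theorems are proved in Sections \ref{s6} and \ref{s7}.

The norms of $L^r(\Omega)$ and $W^{1,r}(\Omega)$ are written $\|\cdot\|_r$ and $\|\cdot\|_{1,r}$, and $\tD\vu$ is the symmetric part of $\nabla\vu$. The positive constants $c$ and $C$ never depend on the approximation parameter $n$.

\section{Constitutive relations. Main results}
\label{s2}

\subsection{Constitutive relations}

The fluid is Newtonian,
\begin{equation}\label{stress}
\tS=\mu\big(\nabla\vu+\nabla\vu^T-\tfrac23\Div\vu\,\tI\big)+\xi\,\Div\vu\,\tI .
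\end{equation}
For the \emph{isothermal gas} we take
\begin{equation}\label{iso}
p=\vr,\qquad \mu>0\ \text{ and }\ \xi\geq0\ \text{ constant}.
\end{equation}
The law $p=a\vr$, $a>0$, reduces to \eqref{iso} by rescaling the velocity.

For the \emph{ideal gas} the pressure, the internal energy and the entropy are
\begin{equation}\label{ideal}
p=R\vr\vt,\qquad e=c_v\vt,\qquad s=c_v\ln\vt-R\ln\vr
\end{equation}
with arbitrary constants $R,c_v>0$. The viscosity $\mu$ is a Lipschitz function and $\xi$ a continuous function of $\vt\geq0$, and for some $\alpha\in[0,1]$
\begin{equation}\label{visc}
C_1(1+\vt)^\alpha\leq\mu(\vt),\,\xi(\vt)\leq C_2(1+\vt)^\alpha .
\end{equation}
The heat flux is $\vq=-\kappa(\vt)\nabla\vt$, where $\kappa$ is continuous on $(0,\infty)$ and
\begin{equation}\label{kappa}
C_3(\vt^{-\ell}+\vt^m)\leq\kappa(\vt)\leq C_4(\vt^{-\ell}+\vt^m).
\end{equation}
Here $C_1,\dots,C_4$, $\ell$ and $m$ are positive. Thus the transport coefficients may be prescribed freely on any compact interval of positive temperatures.

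\subsection{Weak solution}

We use the notions of solution from \cite{NP1,KPPS}. The continuity equation and its renormalized form are
\begin{gather}
\int_\Omega\vr\vu\cdot\nabla\psi\dx=0,\label{cont}\\
\int_\Omega\Big(b(\vr)\vu\cdot\nabla\psi+\big(b(\vr)-\vr b'(\vr)\big)\Div\vu\,\psi\Big)\dx=0\label{ren}
\end{gather}
for all $\psi\in C^1(\overline\Omega)$ and all $b\in C^1([0,\infty))$ such that $b(0)=0$ and $b'$ has bounded support. The momentum equation reads
\begin{equation}\label{mom}
\int_\Omega\big((\vr\vu\otimes\vu-\tS):\nabla\vp+p\,\Div\vp+\vr\vf\cdot\vp\big)\dx=0 .
\end{equation}
It is required for all $\vp\in C^1_0(\Omega)$ (compact support) in the Dirichlet case, and for all $\vp\in C^1(\overline\Omega)$ with $\vp\cdot\vn=0$ on $\partial\Omega$ in the Navier case. The total energy balance and the entropy inequality are
\begin{gather}
-\int_\Omega\big((\tfrac12\vr|\vu|^2+\vr e+p)\vu+\vq-\tS\vu\big)\cdot\nabla\psi\dx+\int_{\partial\Omega}L(\vt-\vt_0)\psi\dS=\int_\Omega\vr\vf\cdot\vu\,\psi\dx,\label{ene}\\
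\int_\Omega\Big(\frac{\tS:\nabla\vu}{\vt}+\frac{\kappa|\nabla\vt|^2}{\vt^2}\Big)\psi\dx+\int_{\partial\Omega}L\Big(\frac{\vt_0}{\vt}-1\Big)\psi\dS\leq\int_\Omega\Big(\frac{\kappa\nabla\vt}{\vt}-\vr s\vu\Big)\cdot\nabla\psi\dx .\label{ent}
\end{gather}
Whenever one of these relations is asserted, all terms in it are integrable.

\begin{df}[Barotropic flow]\label{d1}
A pair $(\vr,\vu)$ with $0\leq\vr\in L^1(\Omega)$ and $\vu\in W^{1,2}_0(\Omega)$ is a renormalized weak solution of the barotropic problem if \eqref{mass} and \eqref{cont}--\eqref{mom} hold (Dirichlet case) and
\begin{equation}\label{enin}
\int_\Omega\tS:\nabla\vu\dx\leq\int_\Omega\vr\vf\cdot\vu\dx .
\end{equation}
\end{df}

\begin{df}[Heat conducting flow]\label{d2}
Let $0\leq\vr\in L^1(\Omega)$, let $\vu\in W^{1,r}(\Omega)$, $r=\frac{6m}{3m+1-\alpha}$, have zero trace (zero normal trace in the Navier case), and let $\vt>0$ with $\vt^{m/2},\ln\vt\in W^{1,2}(\Omega)$. The triple $(\vr,\vu,\vt)$ is a renormalized variational entropy solution if \eqref{mass} and \eqref{cont}--\eqref{mom} hold, \eqref{ene} holds for $\psi\equiv1$, and \eqref{ent} holds for all nonnegative $\psi\in C^1(\overline\Omega)$. It is a renormalized weak solution if in addition \eqref{ene} holds for all $\psi\in C^1(\overline\Omega)$.
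\end{df}

\subsection{Main results}

Throughout the paper $\Omega\subset\R^3$ is a bounded domain of class $C^2$. In the Navier case we assume that it is not axially symmetric.

\begin{thm}[Isothermal gas]\label{t_iso}
Assume \eqref{stress} and \eqref{iso}. Let $M>0$ and let $\vf\in L^\infty(\Omega)$ be H\"older continuous near $\partial\Omega$. Then there is a renormalized weak solution in the sense of Definition \ref{d1}. Moreover, $\vr$ and $\vr\vu$ belong to $L^{1+\Theta}(\Omega)$ for some $\Theta>0$, and $\vr|\vu|^j\in L^1_{\rm loc}(\Omega)$ for all $0\leq j<4$.
\end{thm}

\begin{thm}[Ideal gas]\label{t_ideal}
Assume \eqref{stress} and \eqref{ideal}--\eqref{kappa} with $\alpha\in[0,1]$ and $m>1+\alpha$. Let $M,L>0$, $\vf\in L^\infty(\Omega)$ and $\vt_0\in L^1(\partial\Omega)$, $\vt_0\geq T_0>0$.
\begin{itemize}
\item[(i)] For the Dirichlet condition \eqref{Dir}, let
\begin{equation}\label{cond}
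\frac{1-\alpha}{m}+\frac4\ell<1 .
\end{equation}
Then there is a renormalized variational entropy solution which satisfies the total energy balance \eqref{ene} also for all $\psi\in C^1_0(\Omega)$.
\item[(ii)] For the Navier condition \eqref{Nav}, let $\ell>1$. Then there is a renormalized weak solution.
\end{itemize}
In both cases all three equations \eqref{NSF} hold in the sense of distributions, and $\vr$, $\vr\vu$, $\vr\vt\in L^{1+\Theta}(\Omega)$ for some $\Theta>0$.
\end{thm}

\begin{rmk}
Two hypotheses of Theorem \ref{t_ideal} are not made in \cite{KPPS}. The singularity of $\kappa$ at zero prevents the mass from concentrating where $\vt$ is close to zero, and where the pressure therefore says nothing about the density. The lower bound for $\xi$ is used to control $\Div\vu$ with the same weight as the shear. We do not prove existence for the ideal gas if $\kappa$ is bounded near zero or if $\xi=0$. Note also that under the no-slip condition we obtain integrability of $\vr|\vu|^2$ up to the boundary only with a power of the distance as a weight.
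\end{rmk}

We spell out Theorem \ref{t_ideal} for three values of $\alpha$. In the Navier case $\ell=2$ is always admissible; it corresponds to $\vq\sim\nabla(1/\vt)$ at low temperatures.

\medskip
{\bf Case $\alpha=1$}: We need $m>2$ and, in the Dirichlet case, $\ell>4$. The third equation in \eqref{NSF} then holds without any cold pressure, whereas \cite{NP2} and \cite{JNP} need $\gamma>\frac43$ and $\gamma>\frac54$, respectively.

\medskip
{\bf Case $\alpha=\frac12$}: We need $m>\frac32$ and, in the Dirichlet case, $\ell>\frac{8m}{2m-1}$.

\medskip
{\bf Case $\alpha=0$}: This includes constant viscosities. We need $m>1$ and, in the Dirichlet case, $\ell>\frac{4m}{m-1}$. Here \cite{KPPS} requires a cold pressure with $\gamma>\frac53$.

\section{Preliminaries}
\label{s3}

The approximate solutions are supplied by two known results. The first comes from the theory of \cite{Li} and is stated in this form in \cite[Section 2]{PW}. The second is contained in \cite[Theorem 1]{KPPS}; for $\alpha=1$ see also \cite{NP1,JNP}.

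\begin{lem}[Barotropic approximation]\label{l_app1}
Let $\mu>0$ and $\xi\geq0$ be constant, $M>0$, $\vf\in L^\infty(\Omega)$ and $p=\vr^\gamma+\varepsilon\vr^4$ with $1<\gamma\leq2$, $0<\varepsilon\leq1$. Then there is a solution in the sense of Definition \ref{d1} with $\vr\in L^8(\Omega)$.
\end{lem}

\begin{lem}[Heat conducting approximation]\label{l_app2}
Let $\mu,\xi,M,L,\vf,\vt_0$ be as in Theorem \ref{t_ideal}. Let $m>1$ and let the heat conductivity be continuous and comparable to $(1+\vt)^m$ on $[0,\infty)$. Let
$$
p=R\vr\vt+\varepsilon\vr^\Gamma,\qquad e=c_v\vt+\frac{\varepsilon}{\Gamma-1}\vr^{\Gamma-1},\qquad s=c_v\ln\vt-R\ln\vr,
$$
where $\varepsilon>0$ and $\Gamma\geq3$ is sufficiently large in terms of $m$ and $\alpha$. Then, for both \eqref{Dir} and \eqref{Nav}, there is a renormalized weak solution in the sense of Definition \ref{d2} with $\vr\in L^\Gamma(\Omega)$.
\end{lem}

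We write $I[g](x)=\int_\Omega g(y)|x-y|^{-2}\dd y$.

\begin{lem}[Korn inequalities]\label{l_korn}
Let $1<r<\infty$ and let $\vu\in W^{1,r}(\Omega)$ have zero trace, or zero normal trace in the Navier case. Then $\|\vu\|_{1,r}\leq C\|\tD\vu\|_r$ and
$$
|\vu|\leq C\big(\|\vu\|_1+I[|\tD\vu|]\big)\quad\text{a.e. in }\Omega .
$$
\end{lem}

\begin{proof}
The first inequality is classical; see \cite[Section 3]{KPPS}. It suffices to prove the second for smooth $\vu$, without boundary conditions. Each $x\in\Omega$ is the vertex of a cone in $\Omega$ of fixed opening and fixed length $h_0$. For a unit direction $\mathbf e$ of this cone and $h<h_0$,
$$
|\vu(x)\cdot\mathbf e|\leq|\vu(x+h\mathbf e)|+\int_0^{h_0}|\tD\vu(x+h'\mathbf e)|\dd h' .
$$
Now integrate over $\mathbf e$ and over $h\in(h_0/2,h_0)$.
\end{proof}

For $\alpha<1$ the velocity is not known to be in $W^{1,2}$. The next lemma provides a substitute.

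\begin{lem}[Sobolev majorant]\label{l_major}
Let $0\leq t<1$, $g\geq0$, $G\geq1$ and $\|g\|_2+\|G\|_{1,2}\leq C_0$. Then there is $w\geq0$ with $\|w\|_{1,2}\leq C(C_0,t,\Omega)$ and $I[gG^t]\leq w^{1+t}$ a.e. in $\Omega$.
\end{lem}

\begin{proof}
Put $z=I[gG^t]$. Since $gG^t$ is bounded in $L^{3/2}(\Omega)$, we have $\|z\|_3\leq C$. Up to a constant factor, the derivatives of $z$ are the Riesz transforms of $1_\Omega gG^t$. For $t=0$ we can thus take $w=z$.

Let $t>0$. Extend $G$ to a nonnegative function in $W^{1,2}(\R^3)$, fix $q$ with $\max\{1,2t\}<q<2$, and set $W=(\mathcal M(G^q))^{1/q}\geq G$, where $\mathcal M$ is the Hardy--Littlewood maximal operator. The map $G\mapsto W$ is sublinear, commutes with translations and is bounded on $L^2(\R^3)$. Taking difference quotients as in \cite{Ki}, we get $\|W\|_{1,2}\leq C$. By the Coifman--Rochberg theorem \cite{CR}, $W^{2t}$ is an $A_1$ weight whose constant depends only on $2t/q<1$. Hence $W^{-2t}$ is an $A_2$ weight, and the weighted estimate of the Riesz transforms \cite{CF} gives
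$$
\int_{\R^3}|\nabla z|^2W^{-2t}\dx\leq C\int_\Omega g^2G^{2t}W^{-2t}\dx\leq C .
$$
The function $w=(z+W^{1+t})^{1/(1+t)}$ satisfies $w\leq1+z+W$ and $|\nabla w|\leq W^{-t}|\nabla z|+|\nabla W|$, so it has the required properties.
\end{proof}

The following lemma is a direct consequence of the theorems of Dunford--Pettis and Egorov.

\begin{lem}[Products]\label{l_prod}
On a set of finite measure, let $a_n\to a$ a.e. with $a$ finite, let $h_n\rightharpoonup h$ in $L^1$, and let $a_nh_n$ be equi-integrable. Then $a_nh_n\rightharpoonup ah$ in $L^1$.
\end{lem}

We say that $\Div\mathbf w=h$ \emph{in $\overline\Omega$} if $\int_\Omega(\mathbf w\cdot\nabla\psi+h\psi)\dx=0$ for all $\psi\in C^1(\overline\Omega)$. The next result is the commutator lemma of \cite{DL}, applied in $\R^3$ to a Sobolev extension of $\vu$ and the zero extensions of $y$ and $h$.

\begin{lem}[Renormalization]\label{l_DL}
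Let $y\in L^\infty(\Omega)$, $\vu\in W^{1,1}(\Omega)$, $h\in L^1(\Omega)$ and $\Div(y\vu)=h$ in $\overline\Omega$. If $b\in C^1$ and $b(0)=0$, then
$$
\Div(b(y)\vu)=\big(b(y)-yb'(y)\big)\Div\vu+b'(y)h\quad\text{in }\overline\Omega .
$$
\end{lem}

Finally we recall the basic facts on Alexandrov solutions; see \cite[Chapter 2]{Fi} and, for the last statement, \cite[Section 4]{Mc}.

\begin{lem}[Monge--Amp\`ere equation]\label{l_MA}
Let $B\subset\R^3$ be a ball and $0\leq h\leq1$ a measurable function. There is a unique convex $\psi\in C(\overline B)$ which vanishes on $\partial B$ and solves $\det\nabla^2\psi=h$ in the sense of Alexandrov. The map $h\mapsto\psi$ is order reversing and continuous from $L^1(B)$ to $C(\overline B)$, and
$$
\sup_B|\psi|\leq C(B)\Big(\int_Bh\dx\Big)^{1/3}.
$$
For a.e. $y\in B$ the subdifferential $\partial\psi$ is single-valued and differentiable at $y$. Its derivative $\nabla^2\psi(y)$ is symmetric and nonnegative, and $\det\nabla^2\psi(y)=h(y)$.
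\end{lem}

\section{Estimates of the pressure and of the kinetic energy}
\label{s4}

In this section only the momentum equation is used, and no pressure law is assumed.

\subsection{A monotone test function}

The following field replaces the Bogovskii operator.

\begin{lem}\label{l_field}
For every compact $E\subset\Omega$ there is a Lipschitz field $\vP\colon\R^3\to\R^3$ with symmetric gradient such that
$$
0\leq\nabla\vP\leq\tI\ \text{ a.e.},\qquad \Div\vP\geq\tfrac12\ \text{ a.e. in }E,\qquad \|\vP\|_\infty+\|\nabla\vP\|_3^3\leq C(\Omega)|E|^{1/3}.
$$
\end{lem}

\begin{proof}
We may assume $|E|>0$. Let $\overline\Omega\subset B_{r_0}(0)$ and $B=B_{2r_0}(0)$. Choose a continuous function $g$ with compact support such that $1_E\leq g\leq1$ and $|{\rm supp}\,g|\leq2|E|$. We first solve
\begin{equation}\label{MA}
\det\nabla^2\psi(y)=g\big(y+\nabla\psi(y)\big)\ \text{ in }B,\qquad\psi=0\ \text{ on }\partial B .
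\end{equation}
The convex functions on $\overline B$ with $\frac12(|y|^2-4r_0^2)\leq\psi\leq0$ are $2r_0$-Lipschitz and form a compact convex subset $\mathcal C$ of $C(\overline B)$. To $\psi\in\mathcal C$ assign the solution from Lemma \ref{l_MA} with $h(y)=g(y+\nabla\psi(y))$. It lies in $\mathcal C$ because $h\leq1$. This map is continuous, since uniform convergence of convex functions implies a.e. convergence of their gradients. Schauder's theorem gives a solution of \eqref{MA}.

Consider the Moreau envelope
$$
\Phi(x)=\min_{y\in\overline B}\big(\psi(y)+\tfrac12|x-y|^2\big),\qquad x\in\R^3,
$$
and denote the minimizer by $J(x)$. Recall that $\Phi$ is convex and of class $C^{1,1}$, that $\vP:=\nabla\Phi={\rm id}-J$, and that $0\leq\nabla J\leq\tI$. Moreover, for $y\in B$ we have $y=J(x)$ if and only if $x-y\in\partial\psi(y)$. In particular, the right-hand side of \eqref{MA} vanishes a.e. outside $J({\rm supp}\,g)$. As $J$ is $1$-Lipschitz, this set has measure at most $2|E|$. Lemma \ref{l_MA} yields $\sup_B|\psi|\leq C|E|^{1/3}$.

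In $B$ we have $\min\psi\leq\Phi\leq0$, so by convexity $|\vP|\leq C|E|^{1/3}$ in $\overline{B_{r_0}(0)}$. Since $|\nabla\vP|^3\leq C\,\Div\vP$, the divergence theorem in $B_{r_0}(0)$ gives the bound for $\|\nabla\vP\|_3^3$.

It remains to show that $\nabla J(x)$ has an eigenvalue not exceeding $\frac12$ for a.e. $x\in E$. Let $Z$ be a Borel null set which contains $\partial B$ and the points where the last statement of Lemma \ref{l_MA} fails. By the area formula, $\det\nabla J=0$ a.e. in $J^{-1}(Z)$, and there the claim holds. Let now $x\in E$ be a point of differentiability of $J$ with $y=J(x)\notin Z$. Then $x=y+\nabla\psi(y)$, so $\det\nabla^2\psi(y)=g(x)=1$, and $\nabla^2\psi(y)$ has an eigenvalue at least $1$. Differentiating the inclusion $x'-J(x')\in\partial\psi(J(x'))$ at $x'=x$, we find $\nabla J(x)=(\tI+\nabla^2\psi(y))^{-1}$. The claim follows.
\end{proof}

\subsection{Estimates of the pressure}

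Fix $d\in C^2(\R^3)$ such that $0<d\leq1$ in $\Omega$ and $d$ is the signed distance to $\partial\Omega$ near $\partial\Omega$. Let $\vr,P\geq0$ and put
$$
\tT=\vr\vu\otimes\vu+P\,\tI,\qquad\En={\rm tr}\,\tT=\vr|\vu|^2+3P .
$$
We assume that $\En\in L^1(\Omega)$ and that \eqref{mom} holds with $P$ in place of $p$. Fix $\beta\in(0,\frac12)$ and $\sigma\in(\frac32,2]$, and suppose that
$$
N=\|\vr\vf\|_1+\|\tS\|_\sigma+\|d^{-\beta}\tS\|_1<\infty .
$$
By approximation, \eqref{mom} extends to Lipschitz fields which vanish on $\partial\Omega$. We set
\begin{equation}\label{K}
\begin{aligned}
\omega&=d^{\frac32-\beta},&K&=N+\int_\Omega d^{1-\beta}\En\dx&&\text{in the Dirichlet case},\\
\omega&=1,&K&=N+\int_\Omega\En\dx&&\text{in the Navier case}.
\end{aligned}
\end{equation}

\begin{lem}\label{l_basic}
Let $\eta=\frac{2\beta}{27}$. There is $C=C(\Omega,\beta,\sigma)$ such that
\begin{align}
\int_\Omega d^{-\beta}P\dx&\leq CK,\label{e1}\\
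\int_{\Omega\cap B_h(x_0)}\omega\En\dx&\leq CKh&&\text{for all }x_0\in\R^3,\ h>0,\label{e2}\\
\int_EP\dx&\leq CK|E|^\eta&&\text{for all measurable }E\subset\Omega .\label{e3}
\end{align}
\end{lem}

\begin{proof}
\emph{Step 1.} As in \cite{PW}, we test \eqref{mom} by $\big((d+\varepsilon)^{1-\beta}-\varepsilon^{1-\beta}\big)\nabla d$. The scalar factor lies between $0$ and $d^{1-\beta}$. Letting $\varepsilon\to0$ we get
\begin{equation}\label{normal}
\int_\Omega d^{-\beta}\,\tT\nabla d\cdot\nabla d\dx\leq CK .
\end{equation}
Near the boundary $\tT\nabla d\cdot\nabla d\geq P$, and elsewhere $d\geq c$. This proves \eqref{e1}.

\emph{Step 2.} Since $\tT\geq0$, we have $|\tT\nabla d|^2\leq\En\,\tT\nabla d\cdot\nabla d$. Hence
$$
\big|\tT\nabla d^{\frac32-\beta}\big|\leq C\big(d^{1-\beta}\En+d^{-\beta}\,\tT\nabla d\cdot\nabla d\big).
$$
Testing by $d^{\frac32-\beta}\vP$ and using \eqref{normal}, we obtain for every Lipschitz field $\vP$
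\begin{equation}\label{master}
\int_\Omega d^{\frac32-\beta}\,\tT:\nabla\vP\dx\leq CK\big(\|\vP\|_\infty+\|\nabla\vP\|_{\sigma'}\big),\qquad\sigma'=\frac{\sigma}{\sigma-1}<3 .
\end{equation}
For the field from Lemma \ref{l_field} we have $\tT:\nabla\vP\geq P\,\Div\vP\geq\frac12P1_E$. Thus $\int_Ed^{\frac32-\beta}P\dx\leq CK|E|^{1/9}$ for compact $E$, and then for all measurable $E$. We split $E$ at $d=\delta$ and use \eqref{e1}:
$$
\int_EP\dx\leq CK\big(\delta^\beta+\delta^{\beta-\frac32}|E|^{1/9}\big).
$$
The choice $\delta=|E|^{2/27}$ gives \eqref{e3}.

\emph{Step 3.} The field $\vP_h=(x-x_0)(h^2+|x-x_0|^2)^{-1/2}$ satisfies
$$
|\vP_h|\leq1,\qquad|\nabla\vP_h|\leq\frac{C}{|x-x_0|},\qquad\nabla\vP_h\geq\frac1{3h}1_{B_h(x_0)}\tI .
$$
Inserted into \eqref{master}, it gives \eqref{e2} in the Dirichlet case.

In the Navier case, let first $x_0\in\partial\Omega$. The function $z(x)=(x-x_0)\cdot\nabla d(x)-d(x)$ satisfies $|z|\leq C|x-x_0|^2$ and $|\nabla z|\leq C|x-x_0|$ in $\Omega$. Therefore
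$$
\vp=\vP_h-z\,(h^2+|x-x_0|^2)^{-1/2}\,\nabla d
$$
differs from $\vP_h$ by a field bounded in $C^1(\overline\Omega)$ uniformly in $h$ and $x_0$. Moreover, $\vp\cdot\vn=0$ on $\partial\Omega$. Testing by $\vp$ proves \eqref{e2} for $x_0\in\partial\Omega$, and hence whenever $h\geq\delta/2$, where $\delta={\rm dist}(x_0,\partial\Omega)$. If $x_0\in\Omega$ and $h<\delta/2$, we test by $\chi\vP_h$. Here $\chi$ is a cut-off function supported in $B_\delta(x_0)$, equal to one in $B_{\delta/2}(x_0)$, with $|\nabla\chi|\leq C/\delta$. The additional terms are bounded by $CN+C\delta^{-1}\int_{B_\delta(x_0)}\En\dx\leq CK$.
\end{proof}

\subsection{Estimates of the kinetic energy}

A measure with the growth \eqref{e2} may live on a curve, where functions from $W^{1,2}$ have no trace. However, the trace inequality fails only by the logarithm of the smallest scale involved, and \eqref{e3} allows us to discard all scales below a power of the Mach number.

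\begin{prop}\label{p_tail}
Let $v\in W^{1,2}(\Omega)$, $v\geq1$, and assume that $\En\leq C_0v^kP$ a.e. for some $C_0,k>0$. Then for all $q\in[0,2)$ and $A\geq2$
\begin{equation}\label{tail}
\int_{\{v>A\}}\omega\En v^q\dx\leq CK\|v\|_{1,2}^2\,A^{q-2}\ln A,
\end{equation}
where $C$ depends only on $\Omega,\beta,\sigma,C_0,k$ and $q$.
\end{prop}

\begin{proof}
Extend $v$ to a compactly supported function in $W^{1,2}(\R^3)$ with comparable norm. Let $H=1_\Omega\,\omega\En$; we may assume $H\not\equiv0$. Let $\zeta_\delta$, $0<\delta\leq\frac12$, be a standard radial mollifier, let $v_\delta=\zeta_\delta*v$, and let $U$ be the Newtonian potential of $\zeta_\delta*H$. The function $U$ is smooth and positive. Summing \eqref{e2} over dyadic annuli, we get
$$
U(x)\leq C\int_\Omega\frac{H(y)}{\delta+|x-y|}\dd y\leq CK\ln\frac1\delta .
$$
Integration by parts gives
$$
\int_{\R^3}v^2\,\frac{-\Delta U}{U}\dx=\int_{\R^3}\Big(2v\nabla v\cdot\frac{\nabla U}{U}-v^2\frac{|\nabla U|^2}{U^2}\Big)\dx\leq\int_{\R^3}|\nabla v|^2\dx .
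$$
Since $-\Delta U=\zeta_\delta*H\geq0$, Jensen's inequality now yields
\begin{equation}\label{trace}
\int_\Omega v_\delta^2H\dx\leq\int_{\R^3}v^2(-\Delta U)\dx\leq CK\|v\|_{1,2}^2\ln\frac1\delta .
\end{equation}

Let $V\geq2$. The set $E=\{x\in\Omega:|v-v_\delta|>1\}$ has measure at most $C\delta^2\|v\|_{1,2}^2$. On $\{V<v\leq2V\}\setminus E$ we have $v_\delta\geq V/2$ and use \eqref{trace}. On $\{V<v\leq2V\}\cap E$ we have $H\leq CV^kP$ and use \eqref{e3}. Thus
$$
\int_{\{V<v\leq2V\}}H\dx\leq CK\Big(\|v\|_{1,2}^2V^{-2}\ln\frac1\delta+V^k\delta^{2\eta}\|v\|_{1,2}^{2\eta}\Big).
$$
We take $\delta=V^{-(k+2)/(2\eta)}$. As $\|v\|_{1,2}\geq|\Omega|^{1/2}$, the right-hand side is at most $CK\|v\|_{1,2}^2V^{-2}\ln V$. It remains to multiply by $(2V)^q$ and to sum over $V=2^iA$, $i\geq0$.
\end{proof}

\begin{rmk}\label{r_int}
Consider a sequence for which $K$ is bounded. By \eqref{e3}, $P$ is bounded in $L^{1+\Theta}(\Omega)$ whenever $1+\Theta<1/(1-\eta)$. Suppose that $0\leq h\leq CPv^j$ and that $hv^\varepsilon$ is bounded in $L^1(\Omega)$, for some $j,\varepsilon>0$. Writing $h=(hv^\varepsilon)^{\frac j{j+\varepsilon}}(hv^{-j})^{\frac\varepsilon{j+\varepsilon}}$, we see from H\"older's inequality that $h$ is bounded in $L^{1+\Theta}(\Omega)$ for some smaller $\Theta>0$. If $\|v\|_{1,2}$ is bounded too, then by \eqref{tail} this applies to $h=\omega\En v^q$ for each $q\in[0,2)$.
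\end{rmk}

In the Dirichlet case the weights in \eqref{e1} and \eqref{tail} can be balanced. For $\lambda=\frac{2\beta}3<\frac13$ we have $d^{-\beta(1-\lambda)}\omega^\lambda=1$, and therefore
\begin{equation}\label{split}
\vr|\vu|\leq(d^{-\beta}\vr)^{1-\lambda}\,(\omega\En)^\lambda\,|\vu|^{1-2\lambda}.
\end{equation}

\section{Strong convergence of the density}
\label{s5}

The next result serves both problems; in the isothermal case $\vt_n\equiv1$ and $R=1$. The viscosities $\mu>0$ and $\xi\geq0$ are continuous functions of the temperature, and $\nu=\frac43\mu+\xi$.

\begin{prop}\label{p_comp}
Let $(\vr_n,\vu_n)$, $\vr_n\geq0$, satisfy \eqref{cont}, \eqref{ren} and, for $\vp\in C^1_0(\Omega)$, also \eqref{mom} with a pressure $p_n$ and with viscosities $\mu(\vt_n)$, $\xi(\vt_n)$. Assume that for some $\Theta>0$:
\begin{itemize}
\item[(a)] $\vr_n\rightharpoonup\vr$ in $L^{1+\Theta}(\Omega)$, $\vu_n\rightharpoonup\vu$ in $W^{1,1+\Theta}(\Omega)$, and $\vt_n\to\vt\in(0,\infty)$ a.e.;
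\item[(b)] $\vr_n\vu_n$, $p_n$ and $\nu(\vt_n)\nabla\vu_n$ are bounded in $L^{1+\Theta}(\Omega)$, and $\vr_n|\vu_n|^2$ in $L^{1+\Theta}_{\rm loc}(\Omega)$;
\item[(c)] $p_n-R\vr_n\vt_n\to0$ in measure, and $\int_\Omega\frac{\nu(\vt_n)}{\vt_n}|\Div\vu_n|^2\dx\leq C$.
\end{itemize}
Then, for a subsequence, $\vr_n\to\vr$ in $L^1(\Omega)$ and a.e. The limit satisfies \eqref{cont}, \eqref{ren} and, for $\vp\in C^1_0(\Omega)$, also \eqref{mom} with $p=R\vr\vt$.
\end{prop}

\begin{proof}
We may assume that $\vu_n\to\vu$ a.e. and that $\vr_n$ generates a Young measure $\pi_x$. Bars denote weak limits. For bounded continuous $b$ put
$$
Q[b]=\overline{\vr\,b(\vr)}-\vr\,\overline{b(\vr)}=\frac12\iint(z-z')\big(b(z)-b(z')\big)\dd\pi_x(z)\dd\pi_x(z').
$$
Further, let $\Var=\int(z-\vr)^2\dd\pi_x(z)\in[0,\infty]$ and $a=R\vt/\nu(\vt)$. We have to prove that $\Var=0$.

\emph{Step 1: effective viscous flux.} We claim that
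\begin{equation}\label{evf}
\overline{b(\vr)\Div\vu}=\overline{b(\vr)}\,\Div\vu+aQ[b].
\end{equation}
Let $\vp_n=\nabla\Delta^{-1}\big[1_\Omega(b(\vr_n)-\overline{b(\vr)})\big]$. Then $\vp_n\to0$ uniformly in $\Omega$, and $\nabla\vp_n$ is symmetric and bounded in $L^j(\Omega)$ for each $j<\infty$. Testing \eqref{mom} by $\chi\vp_n$ with $\chi\in C^\infty_0(\Omega)$, we find
$$
\int_\Omega\chi\big(\vr_n\vu_n\otimes\vu_n:\nabla\vp_n+p_n\Div\vp_n-\tS_n:\nabla\vp_n\big)\dx\to0 .
$$
The functions $\vr_n\vu_n\cdot\nabla\varphi_n^i=\Div(\vr_n\vu_n\varphi_n^i)$ are equi-integrable and tend to zero in distributions, hence weakly in $L^1$. By (b), their products with $\chi u_n^i$ are equi-integrable. So the convective term tends to zero by Lemma \ref{l_prod}.

Since $p_n-R\vt\vr_n\to0$ in measure, the equi-integrable sequence $p_n\Div\vp_n$ converges weakly to $R\vt\,Q[b]$. Finally,
$$
\tS_n:\nabla\vp_n=\nu(\vt_n)\Div\vu_n\,\Div\vp_n+2\mu(\vt_n)\Big(\sum_{i,j}\partial_ju_n^i\,\partial_i\varphi_n^j-\Div\vu_n\,\Div\vp_n\Big).
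$$
The last bracket equals $\Div\big((\vp_n\cdot\nabla)\vu_n-\vp_n\Div\vu_n\big)$, so it tends to zero weakly in $L^1$. Applying Lemma \ref{l_prod} to both terms, we obtain \eqref{evf}.

\emph{Step 2: integrability of the variance.} For $k>0$ let
$$
b_k(z)=\frac{kz}{k+z},\qquad g_k(z)=b_k(z)-zb_k'(z)=\frac{kz^2}{(k+z)^2}.
$$
Both functions are bounded, nondecreasing and $1$-Lipschitz. Moreover $0\leq g_k\leq b_k\leq z$, and $b_k\to z$, $g_k\to0$ pointwise as $k\to\infty$. The variance $\Var_k$ of $b_k$ with respect to $\pi_x$ thus satisfies $\Var_k\leq Q[b_k]$.

Let $\Omega'\subset\Omega$ be a set on which $a$ and $1/a$ are bounded and $R\vt_n/\nu(\vt_n)\to a$ uniformly. By (c), $\limsup_n\int_{\Omega'}a^{-1}|\Div\vu_n|^2\dx\leq C$ with $C$ independent of $\Omega'$. From \eqref{evf} and the Cauchy--Schwarz inequality,
$$
\int_{\Omega'}a\Var_k\dx\leq\lim_{n\to\infty}\int_{\Omega'}\big(b_k(\vr_n)-\overline{b_k(\vr)}\big)\Div\vu_n\dx\leq C\Big(\int_{\Omega'}a\Var_k\dx\Big)^{1/2}.
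$$
By Egorov's theorem such sets exhaust $\Omega$. Fatou's lemma and weak lower semicontinuity give
\begin{equation}\label{var}
a\Var\in L^1(\Omega),\qquad a^{-1}|\Div\vu|^2\in L^1(\Omega).
\end{equation}

\emph{Step 3: the limit is renormalized.} By truncation and dominated convergence, \eqref{ren} extends to $b=b_k$. Letting $n\to\infty$, we find for $y_k=\overline{b_k(\vr)}$
$$
\Div(y_k\vu)=h_k:=\overline{g_k(\vr)}\,\Div\vu+aQ[g_k]\quad\text{in }\overline\Omega .
$$
We apply Lemma \ref{l_DL} with a function $b$ admissible in \eqref{ren}. Since $0\leq\overline{g_k(\vr)}\leq y_k$ and $0\leq Q[g_k]\leq\Var$, we have
$$
|b'(y_k)h_k|\leq C\big(|\Div\vu|+a\Var\big)\in L^1(\Omega).
$$
As $\Var<\infty$ a.e., we also have $h_k\to0$ and $y_k\to\vr$ a.e. Dominated convergence shows that $(\vr,\vu)$ satisfies \eqref{ren}.

\emph{Step 4: conclusion.} Taking $b=b_j$ and $\psi\equiv1$ in \eqref{ren}, we get $\int_\Omega g_j(\vr)\Div\vu\dx=0$ for all $j>0$. Since $b_k=\int_0^kg_j\,j^{-1}\dd j$, it follows that $\int_\Omega b_k(\vr)\Div\vu\dx=0$. The same holds for $(\vr_n,\vu_n)$. Therefore \eqref{evf} gives
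$$
\int_\Omega aQ[b_k]\dx=\int_\Omega\big(b_k(\vr)-y_k\big)\Div\vu\dx .
$$
The integrand on the right tends to zero a.e. It is bounded by $\Var^{1/2}|\Div\vu|$, which is integrable by \eqref{var}. On the left, $0\leq Q[b_k]\to\Var$ a.e. Hence $\Var=0$, so $\pi_x$ is a Dirac mass and $\vr_n\to\vr$ in $L^1(\Omega)$. The limit passage in \eqref{cont} and \eqref{mom} follows from (b), (c), Vitali's theorem and Lemma \ref{l_prod}.
\end{proof}

\section{Proof for the isothermal gas}
\label{s6}

Let $(\vr_n,\vu_n)$ be the solution from Lemma \ref{l_app1} for
$$
p_n=\vr_n^{1+1/n}+\frac1n\vr_n^4 .
$$
We omit the index $n$ until the limit passage. Write $\vf=\mathbf g+\vf_0$, where $\mathbf g\in C^{0,\varkappa}(\R^3)$ for some $\varkappa\in(0,1)$ and $\vf_0\in L^\infty(\Omega)$ vanishes near $\partial\Omega$. Fix $\sigma=2$ and $\beta\in(\frac38,\frac12)$ with $2(1-2\beta)<\varkappa/2$, and set
$$
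P=1+p_n,\qquad v=1+|\vu|,\qquad D=3+\|\vu\|_{1,2}.
$$
Adding a constant to the pressure does not change \eqref{mom}. We have $\vr\leq P$, $\En\leq3v^2P$ and $N+\|v\|_{1,2}\leq CD$. Thus all results of Section \ref{s4} apply.

\subsection{Estimates in terms of the dissipation}

We first show that
\begin{equation}\label{KD}
K\leq CD^2\ln D .
\end{equation}
Since $|\{\vr>z\}|\leq M/z$, estimate \eqref{e3} gives $\int_\Omega P\dx\leq C(z)+CK(M/z)^\eta$. With $z$ large and fixed, $3\int_\Omega P\dx\leq C+K/4$.

Next let $A\geq2$ and $q=1/(1-\beta)<2$. Where $d^{1-\beta}v^2\leq A^2$, we have $d^{1-\beta}\vr|\vu|^2\leq A^2\vr$. Elsewhere $v>A$ and $d^{1-\beta}=\omega d^{-1/2}\leq\omega(v/A)^q$. By \eqref{tail},
$$
\int_\Omega d^{1-\beta}\vr|\vu|^2\dx\leq MA^2+CKD^2A^{-2}\ln A .
$$
If $A=A_0D(\ln D)^{1/2}$ with a large constant $A_0$, the last term is at most $K/4$. As $K$ is finite, \eqref{KD} follows from \eqref{K}.

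Now take $q=(1-2\lambda)/\lambda$, which is less than $2$ because $\beta>\frac38$. From \eqref{split}, H\"older's inequality, \eqref{e1} and \eqref{tail} we obtain
\begin{equation}\label{mtail}
\int_{\{v>A\}}\vr|\vu|\dx\leq CK\big(D^2A^{q-2}\ln A\big)^\lambda,\qquad A\geq2 .
\end{equation}
Since $\lambda(q-1)=1-2\beta$, the choice $A=D^2$ yields
\begin{equation}\label{mD}
\|\vr\vu\|_1\leq MD^2+CD^{2+2(1-2\beta)}(\ln D)^2\leq CD^{2+\varkappa/2}.
\end{equation}

\subsection{Energy estimate}

Inequality \eqref{enin} gives $D^2\leq C\big(1+\int_\Omega\vr\vf\cdot\vu\dx\big)$, so \eqref{mD} just fails to close the estimate. We gain the missing power from the continuity equation. The idea is to subtract from the force a gradient which almost coincides with it on the planes where the velocity is large.

Extend $\vu$ by zero. For $i=1,2,3$ let
$$
Z_i=\Big\{z\in\R:\int_{\{x_i=z\}}|\nabla\vu|^2\dS>D^3\Big\},\qquad\text{so that }|Z_i|\leq\frac1D .
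$$
For a.e. $z\notin Z_i$ and every $j<\infty$, the two-dimensional Sobolev inequality bounds the norm of $\vu$ in $L^j(\{x_i=z\})$ by $C(j)D^{3/2}$. Hence
$$
E_i=\{x\in\Omega:x_i\notin Z_i,\ |\vu(x)|>D^{7/4}\}\quad\text{satisfies}\quad|E_i|\leq C(j)D^{-j/4}.
$$
By \eqref{KD}, the right-hand side of \eqref{mtail} is bounded by a constant if $A=D^{j_0}$ with a sufficiently large fixed $j_0$. Using \eqref{e3} and then choosing $j$ large, we get
\begin{equation}\label{good}
\int_{\{x\in\Omega:\,x_i\notin Z_i\}}\vr|\vu|\dx\leq MD^{7/4}+CD^{j_0}K|E_i|^\eta+C\leq CD^{7/4}.
\end{equation}

Let $\widetilde{\mathbf g}$ be the mollification of $\mathbf g$ at the scale $1/D$. Then $|\mathbf g-\widetilde{\mathbf g}|\leq CD^{-\varkappa}$ and $|\nabla\widetilde{\mathbf g}|\leq CD^{1-\varkappa}$. The Lipschitz function
$$
\psi(x)=\sum_{i=1}^3\widetilde g_i(x)\,\big|Z_i\cap(-\infty,x_i)\big|
$$
therefore satisfies $|\partial_i\psi-g_i1_{Z_i}(x_i)|\leq CD^{-\varkappa}$ a.e. It is admissible in \eqref{cont}, because $\vr\vu\in L^1(\Omega)$. By \eqref{good} and \eqref{mD},
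$$
\int_\Omega\vr\vu\cdot\mathbf g\dx=\int_\Omega\vr\vu\cdot(\mathbf g-\nabla\psi)\dx\leq CD^{7/4}+CD^{2-\varkappa/2}.
$$
Since $\vf_0$ vanishes near the boundary, $\int_\Omega\vr\vu\cdot\vf_0\dx\leq C(MK)^{1/2}\leq CD^{7/4}$. Altogether $D^2\leq C(D^{7/4}+D^{2-\varkappa/2})$, and we conclude that
$$
D+K\leq C .
$$

\subsection{Limit passage}

By \eqref{mtail}, $\vr_n|\vu_n|v_n^\varepsilon$ is bounded in $L^1(\Omega)$ for small $\varepsilon>0$. Remark \ref{r_int} shows that $p_n$, $\vr_n$, $\vr_n\vu_n$ and $\omega\vr_n|\vu_n|^2$ are bounded in some $L^{1+\Theta}(\Omega)$. Since $z^{1+1/n}+z^4/n\to z$ locally uniformly and the mass is fixed, $p_n-\vr_n\to0$ in measure. Hence Proposition \ref{p_comp} applies to a subsequence.

The limit satisfies \eqref{mass} and \eqref{cont}--\eqref{mom}. As $\vr_n\vu_n\to\vr\vu$ in $L^1(\Omega)$, inequality \eqref{enin} follows by weak lower semicontinuity. Finally, \eqref{tail} and Fatou's lemma give $\omega\vr|\vu|^j\in L^1(\Omega)$ for $0\leq j<4$. This completes the proof of Theorem \ref{t_iso}.

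\section{Proof for the ideal gas}
\label{s7}

Let $(\vr_n,\vu_n,\vt_n)$ be the solution from Lemma \ref{l_app2} with a fixed $\Gamma$, with $\varepsilon=1/n$, and with the conductivity $\kappa_n(\vt)=\kappa(\vt+1/n)$. This conductivity is admissible for each $n$. It is comparable to $(\vt+1/n)^{-\ell}+(1+\vt)^m$ uniformly in $n$. We again omit the index of the solution and put
$$
P=1+R\vr\vt+\frac1n\vr^\Gamma,\qquad t=\frac{1-\alpha}{m}<1,\qquad\tau=\frac2\ell<2 .
$$
Note that $P\geq c\vr(\vt+1/n)$, and that \eqref{cond} means $t+2\tau<1$.

\subsection{Energy and entropy estimates}

The entropy inequality with $\psi\equiv1$ gives
\begin{equation}\label{entest}
\int_\Omega\Big(\frac{(1+\vt)^\alpha}{\vt}|\tD\vu|^2+\kappa_n(\vt)|\nabla\ln\vt|^2\Big)\dx+\int_{\partial\Omega}\frac1\vt\dS\leq C .
\end{equation}
Hence $g=(1+\vt)^{(\alpha-1)/2}|\tD\vu|$ and the gradients of $(1+\vt)^{m/2}$ and $(\vt+1/n)^{-\ell/2}$ are bounded in $L^2(\Omega)$. Moreover, $\vt\geq c$ on at least half of $\partial\Omega$. By the Poincar\'e and trace inequalities, $(\vt+1/n)^{-\ell/2}$ is bounded in $W^{1,2}(\Omega)$.

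The mean temperature is not yet controlled. We measure it by the number $\Lambda\geq1$, and define also $G$, through
$$
\Lambda^{m/2}=\frac1{|\Omega|}\int_\Omega(1+\vt)^{m/2}\dx,\qquad G=1+\big|(1+\vt)^{m/2}-\Lambda^{m/2}\big| .
$$
Then $\|G\|_{1,2}\leq C$ and $\Lambda G^{-2/m}\leq1+\vt\leq\Lambda G^{2/m}$. Since $G\leq C$ on half of $\partial\Omega$, the energy balance \eqref{ene} with $\psi\equiv1$ yields
\begin{equation}\label{Lam}
\Lambda\leq C\int_{\partial\Omega}(1+\vt)\dS\leq C\big(1+\|\vr\vu\|_1\big).
\end{equation}

We have $|\tD\vu|=g(1+\vt)^{mt/2}\leq g(\Lambda^{(1-\alpha)/2}+G^t)$ and $\frac1r=\frac12+\frac t6$. Lemma \ref{l_korn} therefore gives
\begin{equation}\label{uest}
\|\vu\|_{1,r}\leq C\Lambda^{\frac{1-\alpha}2},\qquad|\vu|\leq C\big(\Lambda^{\frac{1-\alpha}2}(1+I[g])+I[gG^t]\big).
\end{equation}
Let $w_0$ and $w_t$ be the functions from Lemma \ref{l_major} for the exponents $0$ and $t$, and set
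$$
v=G+(\vt+1/n)^{-\ell/2}+w_0+w_t .
$$
Then $v\geq1$, $\|v\|_{1,2}\leq C$ and $|\vu|\leq C(\Lambda^{(1-\alpha)/2}v+v^{1+t})$. Using $\Lambda^{(1-\alpha)/2}\leq(1+\vt)^{(1-\alpha)/2}+G^t$, we arrive at
\begin{equation}\label{point}
\Lambda v^{-2/m}\leq1+\vt\leq\Lambda v^{2/m},\qquad|\vu|\leq C(1+\vt)^{1/2}v^{1+t},\qquad\vr(1+\vt)\leq CPv^\tau .
\end{equation}
In particular,
\begin{equation}\label{mach}
\En\leq Cv^kP,\qquad k=2+2t+\tau .
\end{equation}
None of these constants depends on $\Lambda$.

\subsection{Estimates of the density}

Define $\sigma$ by $\frac1\sigma=\frac12+\frac{1+\alpha}{6m}$. Then $\sigma>\frac32$, because $m>1+\alpha$. In the Navier case let $\beta=\frac14$. In the Dirichlet case we choose $\beta<\frac12$ so close to $\frac12$ that $\lambda=\frac{2\beta}3$ satisfies
\begin{equation}\label{jj}
j:=\tau(1-\lambda)+(1+t)(1-2\lambda)<2\lambda .
\end{equation}
This is possible, since for $\lambda=\frac13$ the inequality is exactly \eqref{cond}.

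By \eqref{point}, $|\tS|\leq Cg(1+\vt)^{(1+\alpha)/2}\leq C\Lambda gv^{(1+\alpha)/m}$. The trace inequality on the level sets of $d$ near $\partial\Omega$ gives $\|d^{-\beta}v\|_2\leq C$, as $2\beta<1$. Hence $N\leq C\Lambda$, and the results of Section \ref{s4} apply. We claim that
\begin{equation}\label{KL}
K\leq C\Lambda .
\end{equation}
We divide the integral in \eqref{K} into three parts.

Consider first $\{v>A\}$. In the Navier case, \eqref{tail} with $q=0$ shows that its contribution is at most $K/4$ for a large constant $A$. In the Dirichlet case we have $k<4$, and by \eqref{mach}
$$
d^{1-\beta}\En\leq C(d^{-\beta}P)^{1/3}\big(\omega\En v^{k/2}\big)^{2/3}.
$$
The same conclusion then follows from \eqref{e1} and \eqref{tail}. With this $A$ fixed, the contribution of $\{v\leq A,\ \vr>z\}$ is at most $CA^kK(M/z)^\eta$ by \eqref{mach} and \eqref{e3}. This is less than $K/4$ for a large constant $z$. On the remaining set, $\En\leq CA^kP\leq C(A,z)\Lambda$. Since $K$ is finite, \eqref{KL} follows.

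In the Navier case, $\|\vr\vu\|_1\leq(MK)^{1/2}\leq C\Lambda^{1/2}$, so \eqref{Lam} gives $\Lambda\leq C$. Moreover, $\vr(1+|\vu|)\leq C\En v^\tau$ with $\tau<2$.

In the Dirichlet case, \eqref{split} and \eqref{point} give
$$
\vr(1+|\vu|)\leq C(1+\vt)^{-1/2}(d^{-\beta}P)^{1-\lambda}(\omega\En)^\lambda v^j .
$$
For the term $\vr$ we used $P\leq\En$ and $\tau\leq j$. By \eqref{jj} we can choose $\varepsilon\in(0,\frac12)$ with $j+3\varepsilon<2\lambda$. As $(1+\vt)^{-1/2}\leq\Lambda^{-\varepsilon}v^{2\varepsilon}$, H\"older's inequality, \eqref{e1} and \eqref{tail} with $q=(j+3\varepsilon)/\lambda$ yield
$$
\int_\Omega\vr(1+|\vu|)v^\varepsilon\dx\leq C\Lambda^{-\varepsilon}K\leq C\Lambda^{1-\varepsilon}.
$$
Again \eqref{Lam} gives $\Lambda\leq C$.

In both cases $K\leq C$. By \eqref{uest} and Remark \ref{r_int}, there is $\Theta>0$ such that
\begin{equation}\label{final}
\|\vu\|_{1,r}+\|P\|_{1+\Theta}+\|\vr(1+|\vu|)\|_{1+\Theta}+\|\omega\En v^{1+t}\|_{1+\Theta}\leq C .
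\end{equation}
Furthermore, we now have
\begin{equation}\label{point2}
|\vu|\leq Cv^{1+t},\qquad1+\vt\leq Cv^{2/m},\qquad\kappa_n(\vt)\leq Cv^2 .
\end{equation}

\subsection{Limit passage}

By \eqref{entest} and \eqref{point2}, $\ln\vt_n$ and $\vt_n^{m/2}$ are bounded in $W^{1,2}(\Omega)$. We pass to a subsequence along which they converge weakly. We may also assume that $\vt_n\to\vt\in(0,\infty)$ a.e. in $\Omega$ and a.e. on $\partial\Omega$, that $\vu_n\to\vu$ weakly in $W^{1,r}(\Omega)$ and a.e., and that $\vr_n\rightharpoonup\vr$ in $L^{1+\Theta}(\Omega)$. The traces of $\vt_n$ are bounded in $L^{2m}(\partial\Omega)$, so they converge in $L^1(\partial\Omega)$.

The sequence $\nu(\vt_n)\nabla\vu_n$ is bounded in $L^\sigma(\Omega)$, since $\frac{\alpha}{3m}+\frac1r=\frac1\sigma$. Also $\vr_n^\Gamma/n\to0$ in measure. Together with \eqref{entest} and \eqref{final}, this verifies the assumptions of Proposition \ref{p_comp}. Thus $\vr_n\to\vr$ a.e. and in $L^1(\Omega)$, and \eqref{mass} and \eqref{cont}--\eqref{mom} hold with $p=R\vr\vt$. In the Navier case $\omega=1$, so \eqref{mom} is preserved for all tangential test functions.

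\medskip
\emph{Total energy balance.} The convective flux in \eqref{ene} converges a.e. to $(\frac12\vr|\vu|^2+c_v\vr\vt+R\vr\vt)\vu$ and is bounded by $C\En_nv_n^{1+t}$. By \eqref{final} it converges in $L^1_{\rm loc}(\Omega)$, and in $L^1(\Omega)$ in the Navier case. By \eqref{point2},
$$
|\tS_n\vu_n|+\kappa_n(\vt_n)(1+\vt_n)|\nabla\ln\vt_n|\leq C\big(g_n+\kappa_n(\vt_n)^{1/2}|\nabla\ln\vt_n|\big)v_n^{1+2/m}.
$$
The bracket on the right is bounded in $L^2(\Omega)$, $v_n$ is bounded in $L^6(\Omega)$, and $1+2/m<3$. Hence the left-hand side is equi-integrable. Lemma \ref{l_prod} identifies the weak $L^1$ limits of $\tS_n\vu_n$, $\kappa_n(\vt_n)\nabla\vt_n$ and $\kappa_n(\vt_n)\nabla\ln\vt_n$. Finally, $\vr_n\vu_n\to\vr\vu$ in $L^1(\Omega)$. This proves \eqref{ene} for $\psi\equiv1$ and for $\psi\in C^1_0(\Omega)$, and for all $\psi\in C^1(\overline\Omega)$ in the Navier case.

\medskip
\emph{Entropy inequality.} The entropy production is a sum of squares of expressions which are linear in $\nabla\vu_n$ or $\nabla\ln\vt_n$, with a.e. convergent coefficients. These expressions are bounded in $L^2(\Omega)$, and Lemma \ref{l_prod} identifies their weak limits. So the first integral in \eqref{ent} is lower semicontinuous. The boundary integral is lower semicontinuous by Fatou's lemma.

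Only the flux $\vr_ns(\vr_n,\vt_n)\vu_n$ remains. It converges a.e., and we check that it is equi-integrable. With $y_n=\ln^+\frac1{n\vt_n}$ we have $|\ln\vt_n|\leq C(1+\ln v_n)+y_n$, whence
$$
|\vr_ns(\vr_n,\vt_n)\vu_n|\leq C|\vu_n|+C\vr_n|\vu_n|\big(1+\ln^+\vr_n+\ln v_n\big)+C\vr_n|\vu_n|y_n .
$$
The functions $\ln^+\vr_n$ and $\ln v_n$ are bounded in every Lebesgue space with finite exponent. By \eqref{final}, the first two terms are therefore equi-integrable. On $\{y_n>0\}$ we have $\kappa_n(\vt_n)\geq cn^\ell$, and for large $n$ the function $y_n$ vanishes on half of $\partial\Omega$. Thus \eqref{entest} gives $\|y_n\|_6\leq Cn^{-\ell/2}$. Since $\|\vr_n\|_2\leq C\|\vr_n\|_\Gamma\leq Cn^{1/\Gamma}$, $\|\vu_n\|_3\leq C$ and $\ell>1$,
$$
\int_\Omega\vr_n|\vu_n|y_n\dx\leq Cn^{\frac1\Gamma-\frac\ell2}\to0 .
$$
Hence \eqref{ent} holds for the limit, and the proof of Theorem \ref{t_ideal} is complete.

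\end{document}
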